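# The orientation order of higher real K-theory at odd primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bhattacharya and Chatham that, at height $f(p-1)$, the tautological line bundle has $E^{hC_p}$-orientation order exactly $p^f$. We also prove explicit periodicities for all higher real K-theories at odd primes, including the 972-periodicity of $E_6^{hC_9}$ conjectured by Hill, Hopkins and Ravenel. The proofs include a complete computation of the $C_p$-Tate spectral sequence at every height.

## 1. Results

Let $p$ be an odd prime and $\Gamma$ a formal group of height $h=f(p-1)$ over a perfect field $k$ of characteristic $p$. Let $E$ be its Lubin–Tate theory, let $G=\langle g\rangle\subset\operatorname{Aut}(\Gamma)$ have order $p$, and put $EO=E^{hG}$.

The *orientation order* $\Theta$ is the least $d>0$ for which $d$ times the tautological bundle on $\mathbb{CP}^\infty$ is $EO$-orientable. The $\Theta$-fold sum of every complex vector bundle is then $EO$-orientable [BC, Lemma 2.18]. Bhattacharya and Chatham [BC, §1] conjectured that $\Theta=p^f$. The best previous results were these.

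* $\Theta=p$ when $f=1$ (Chatham [Ch]).
* $\Theta$ divides $p^{p^f-1}$ in general [BC].
* At $p=2$ the conjecture follows from work of Kitchloo–Wilson [KW] and Hahn–Shi [HS]. Both use Real bordism, which has no known odd-primary analogue [HSW].

**Theorem A.** *For every odd $p$ and every $f\ge1$, we have $\Theta=p^f$.*

**Theorem B.** *Let $\Pi\subset\operatorname{Aut}(\Gamma)$ be finite, of order divisible by $p$. Then $E^{h\Pi}$ is $2|\Pi|p^f$-periodic. For $\Pi=G$ this is the minimal period.*

In particular $E_6^{hC_9}$ is 486-periodic at $p=3$. This proves the Hill–Hopkins–Ravenel conjecture that it is 972-periodic [BR, Conjecture 0.1(2)]. The recent preprint [OA] on the 3-primary Kervaire problem leaves that conjecture open. Theorem B is the odd-primary counterpart of the main theorem of [D+].

Both proofs use the following computation. Write $\operatorname{Tr}=\sum_a g^a$, $\operatorname{Nm}=\prod_a g^a$ and $\Lambda=\mathbb Z_{(p)}[G]/(\operatorname{Tr})$. Let $b$ generate $\hat H^{-2}(G;\mathbb Z)$.

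**Theorem C.** *Let $k=\bar k$. There are trace-zero elements $x_1,\dots,x_f\in E_{-2}$ for which $E_*$ is equivariantly a completion of $W(k)\otimes\operatorname{Sym}(\bigoplus_i\Lambda x_i)[1/\operatorname{Nm}x_f]$. The Tate spectral sequence has*
$$\hat H^*(G;E_*)=\mathcal A[b^{\pm1}]\otimes\textstyle\bigwedge(h_1,\dots,h_f),\qquad \mathcal A=k[[y_1,\dots,y_{f-1}]][\Delta^{\pm1}].$$
*The $h_i$ and the elements of $\mathcal A$ are permanent cycles. All differentials are generated by*
$$d_{2p^i-1}\big(b^{p^{i-1}}\big)=h_i,\qquad d_{2(p-1)(p^i-1)+1}\big(b^{(p-1)p^{i-1}}h_i\big)=\delta_i\qquad(1\le i\le f),$$
*where $\delta_i\in\mathcal A^\times y_i$ for $i<f$, and $\delta_f\in\mathcal A^\times$.*

For $f=1$ this is due to Hopkins and Miller. The general computation was announced by Hill, Hopkins and Ravenel (see [Hi, Ra]), but I know of no complete proof in the literature. For $(p,h)=(3,6)$, the coefficient model and finite-page statements appear in [OA]. We prove Theorem C in full.

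**Method.** The key idea comes from Duan–Hill–Li–Liu–Shi–Wang–Xu [D+]: the norm turns periodicities for a subgroup into periodicities for the whole group. We apply it to $\mathbb T\subset G\times\mathbb T$, where $\mathbb T$ is the circle, so that a periodicity is a Thom class over $\mathbb{CP}^\infty$. The normed Thom class gives the identity $\operatorname{tr}(1)=p$, which replaces the input from Real bordism. It also controls the obstructions in Theorem A.

Other borrowed ideas are the freeness of the $\mathbb T$-Tate spectrum [BC], Toda's extended powers [To], the use of norms and power operations for these differentials (Hill–Hopkins–Ravenel), and spoke spheres [HSW].

## 2. Conventions

Spectra are $p$-local. A $G$-spectrum means a spectrum with $G$-action, except at one marked place in Lemma 1. Let $\mathfrak m\subset E_*$ be the maximal homogeneous ideal and $u\in E_2$ a unit. Put $W=W(k)$, $n_i=p^i-1$ and $q=n_f$.

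**The field.** The theory $\bar E$ over $\bar k$ is the $K(h)$-local base change of $E$ along the map of spherical Witt vectors $\mathbb S_{W(k)}\to\mathbb S_{W(\bar k)}$ [Lu, §5.2]. That map has a linear retraction, so $E\to\bar E$ has an equivariant $E$-linear retraction. The retraction preserves Thom classes. It also takes a unit to a unit, once we rescale by $W(\bar k)^\times$ to make it congruent to a power of $u$ modulo $\mathfrak m$. We may therefore assume $k=\bar k$.

**The ring $R$.** The centralizer of $g$ in $\operatorname{End}(\Gamma)\otimes\mathbb Q$ is a division algebra of degree $f$ over $\mathbb Q_p(g)$. It contains a cyclic group $\mu\supset\mu_{p-1}$ of order $q$, which acts faithfully on $E_2/\mathfrak m$. Put $R=E^{h\mu}$ and $e=\tau_{\ge0}R$. The ring $R_*=E_*^\mu$ is concentrated in degrees divisible by $2(p-1)$, and $R_{2n}\subset\mathfrak m$ unless $q\mid n$.

**The Tate filtration.** For an even $G$-spectrum $M$ put $F^wM=(\tau_{\ge2w}M)^{tG}$. This filtration is complete and multiplicative [NS, I.2.6, I.3.1], and
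$$\pi_d(F^w/F^{w+1})=\hat H^{2w-d}(G;\pi_{2w}M).$$
We call $w$ the *weight* and $d$ the *stem*. The differential $d_{2n+1}$ raises weight by $n$. The *leading term* of a class in $F^w$ is its image in $F^w/F^{w+1}$.

Let $\lambda$ be a faithful complex character of $G$, with Euler class $b^{-1}$. Let $\rho=\mathbb C[G]$, so that $S^\rho\simeq S^{2+(p-1)\lambda}$. The map $a:S^0\to S^\lambda$ kills transfers and is an equivalence on Tate constructions. We use two standard facts.

* **(T1)** $F^w(S^\lambda\otimes M)=F^{w-1}M$, and $a$ induces the structure map $F^wM\to F^{w-1}M$.
* **(T2)** If $M$ is connective, then $\pi_{-1}M^{hG}=\pi_{-1}M^{tG}$ and $\pi_0M^{tG}=\pi_0M^{hG}/\text{transfers}$.

**Norms.** A class $v\in E_{2n}$ has a norm $N(v):S^{n\rho}\to\tau_{\ge2pn}E$. It gives a class $\delta(v)\in\pi_{2n}F^{pn}E$ with leading term
$$\bar\delta(v)=(-b^{1-p})^n\operatorname{Nm}v.$$
The map $\bar\delta$ is a $G$-invariant ring homomorphism. The same construction works for $R$. Since $\bar\delta(W)=k$, all differentials are $k$-linear. The class $N(u)$ gives $S^\rho\otimes E\simeq E$.

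**Projective spaces.** Let $L$ be the standard character of $\mathbb T$, and put $V=L\otimes\rho$. Let $P_m=S(mV)/\mathbb T=\mathbb P(m\rho)$ and $P=\bigcup_m P_m$. A representation $U$ of $G\times\mathbb T$ defines a bundle on $P$, with Thom spectrum $P^U\simeq(S^U)_{h\mathbb T}$. For $m\geq1$ we have $P^{mV}\simeq P/P_m$.

The bundle $V$ is the pullback of $L^{\times p}$ along the twisted diagonal $P\to P^{\times p}$. Hence the norm of a nonequivariant Thom class for $mL$ is an equivariant Thom class
$$Y_m:P^{mV}\to S^{m\rho}\otimes E\qquad(m\in\mathbb Z).$$

## 3. Two consequences of the norm

**Lemma 1.** *In $\pi_0E^{hG}$, and hence in its subring $\pi_0e^{hG}$, we have $\operatorname{tr}(1)=p$.*

*Proof.* Since $TP_m\oplus\mathbb C=mV$, the Pontryagin–Thom construction gives maps
$$\chi_m:S^{-2}\to P_m^{-mV}\to P^{-mV}.$$
They are compatible as $m$ varies, because $P_m\subset P_{m+1}$ is the transverse zero locus of an equivariant section of $V$. So they induce an equivariant map
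$$\mathcal E=L_{K(h)}\operatorname{colim}_mF(P^{-mV},E)\longrightarrow\Sigma^2E.$$

Here $\pi_*\mathcal E=E_*((x))^\wedge_{\mathfrak m}$. Its degree-zero part is a local ring, and $G$ acts faithfully on the residue field $k((x))$. It therefore contains an element of trace 1. Thus $H^{>0}(G;\pi_*\mathcal E)=0$, and $\pi_*\mathcal E^{hG}$ injects into $\pi_*\mathcal E$.

Let $\xi:P^{-V}\to\Sigma^{-2}E$ be $Y_{-1}$ followed by the map $S^{-\rho}\to S^{-2}$ dual to the inclusion of fixed points. It is nonequivariantly null, so it vanishes in $\pi_2\mathcal E^{hG}$. Hence $\xi\chi_1=0$ in $\pi_0E^{hG}$.

The same construction works in *genuine* $G$-spectra with the norm $N_1^GMU$ of [HHR] in place of $E$. It lifts $\xi\chi_1$ to a class $\omega\in\pi_0^GN_1^GMU$. This group is the Burnside ring, because the cofibre of $\mathbb S\to N_1^GMU$ has 2-connective underlying spectrum and geometric fixed points.

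The underlying degree of $\omega$ is 0. Its geometric degree is a sum of $p$ signs, one for each fixed point of $P_1$. The two degrees are congruent modulo $p$, and $p$ is odd, so the geometric degree is $\pm p$. Therefore $\omega=\pm(p-[G])$. ∎

Choose a complex orientation $x$ of $e$, and write
$$gx=x+\sum_{j\ge1}c_jx^{j+1},\qquad t_i=c_{n_i}\in R_{2n_i}.$$
The endomorphism $g-1$ of $\Gamma$ has height $f$, since its $(p-1)$st power is $p$ times a unit. So $t_f$ is a unit.

The next lemma has analogues in [HHR] and [OA].

**Lemma 2.** *Each $\delta(c_j)$ maps to zero in $\pi_*F^0R$.*

*Proof.* The Tate diagonal [NS, §III.1] gives a natural ring map $\varphi:e\to(e^{\otimes G})^{tG}\to e^{tG}$. It sends $v$ to the image of $\delta(v)$. The equivariant automorphism $g$ of $e$ induces the identity on $e^{tG}$, so $\varphi g\simeq\varphi$. The complex orientation $y=\varphi(x)$ therefore satisfies $y=y+\sum\varphi(c_j)y^{j+1}$. ∎

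## 4. A power operation

**Lemma 3.** *If $s$ is the generator of $\Lambda$, then*
$$\operatorname{Sym}\Lambda\cong\mathbb Z_{(p)}[\operatorname{Nm}s]\otimes(\mathbb Z_{(p)}\oplus\Lambda)\ \oplus\ (\text{a free }\mathbb Z_{(p)}[G]\text{-module}).$$

*Proof.* This is standard. The only invariant monomials in $\operatorname{Sym}\mathbb Z_{(p)}[G]$ are the powers of the norm. Dividing by the trace element shows that the inclusion of the first summand is a Tate isomorphism. It is injective modulo $p$. So its cokernel is torsion-free and cohomologically trivial, hence free. ∎

Fix an even integer $d$, and let $\mathcal M$ be the fibre of $p:S^{pd-1}\to S^{pd-1}$. Let $C$ be the $\mathbb N$-filtered spectrum with $C^1=S^{d-1}$ and all other terms zero. Its extended power $D=D_pC$ has $D^0=0$ and
$$\operatorname{gr}^jD=D_{p-j}S^d\otimes D_jS^{d-1},$$
which vanishes for $1<j<p$. So the cofibre sequence $D^p\to D^1\to D^1/D^p$ is
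$$D_pS^{d-1}\to\Sigma^{-1}D_pS^d\to S^{pd-1}.\tag{1}$$
By the Leibniz rule, the second map has degree $p$ on the bottom cell. Thus (1) receives a map from $\mathcal M\to S^{pd-1}\xrightarrow{p}S^{pd-1}$.

Let $T$ be an $\mathbb E_\infty$-ring with a map $\eta:\mathbb S/p\to T$ extending the unit. Let $A\to B$ be a map of spectra and $A'\to B'$ a map of $T$-modules. A *power structure* is a $\Sigma_p$-equivariant map of arrows
$$(A^{\otimes p}\to B^{\otimes p})\longrightarrow(A'\to B'),$$
where the action on the target is restricted from a $T$-linear action of $U(p)$.

For dimension reasons, $\mathcal M\to D_pS^{d-1}$ factors through the part lying over the $(p-1)$-skeleton of $B\Sigma_p$. On that skeleton $B\Sigma_p\to BU(p)_{(p)}$ is null, because the reduced cohomology of $B\Sigma_p$ with trivial $p$-local coefficients vanishes below degree $2p-3$. Fix a factorization and a nullhomotopy.

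A class $z\in\pi_d(B/A)$ is a map $(S^{d-1}\to0)\to(A\to B)$. Taking its $p$th power now gives $\phi_z:\Sigma\mathcal M\to B'/A'$. Define
$$\mathcal Pz:\ S^{pd}\xrightarrow{\text{coev}}\mathbb S/p\otimes\Sigma\mathcal M\xrightarrow{\eta\otimes\phi_z}T\otimes B'/A'\to B'/A'.$$
This is natural in the power structure. If $A=A'=0$ and the action is trivial, then $\mathcal Pz=z^p$ by (1).

**Lemma 4.**

(a) *Let $F^\bullet$ be a filtered $\mathbb E_\infty$-ring with $p=0$ in $\pi_0F^0$. Suppose $z\in\pi_d\operatorname{gr}^0$ lifts to $F^0/F^n$, with boundary $\theta$ of leading term $\bar\theta$. Then $z^p$ lifts to $F^0/F^{pn}$. Also $z^{p-1}\bar\theta$ has a lift to $F^n/F^{pn}$ whose boundary is the restriction of $\partial\phi_z$ to the bottom cell of $\mathcal M$.*

(b) *For $T=e^{tG}$ there is a choice of $\eta$ with the following property. Take a $G$-equivariant power structure whose target consists of $e$-modules, with $A$ $2n$-connective and $A'$ $2pn$-connective. Let $z\in\pi_d(B/A)^{tG}$. Then $\mathcal Pz$ lifts to $(B'/\tau_{>2pn}A')^{tG}$.*

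*If the leading term of $\partial z$ is represented by the trace-zero element $s\in\pi_{2n}A$, then the leading term of $\partial\phi_z$ on the bottom cell lies in $\mathbb F_p[b^{\pm1}]\operatorname{Nm}s$.*

*Proof.* (a) For the first claim, apply $\mathcal P$ from $(F^n\to F^0)$ to $(F^{pn}\to F^0)$, and compare with $(0\to\operatorname{gr}^0)$. For the second, the lift of $z$ is a map $C\to F^{n\bullet}$. It extends to $D$, and we use the last term of (1).

(b) By Lemma 1, the units form a commuting square from $\mathbb S\xrightarrow{p}\mathbb S$ to $e_{hG}\to e^{hG}$. Let $\eta$ be the induced map on cofibres. After replacing $e$ by $HR_0$, the homotopy filling the square is unique, since $\pi_1(HR_0)^{hG}=0$. So $\mathbb S/p\to(HR_0)^{tG}$ factors through $H\mathbb Z^{tG}$.

The leading term of $\partial z$ lies in $\hat H^{\rm odd}(G;\pi_{2n}A)$. It therefore comes from a map $\Lambda\to\pi_{2n}A$ sending the generator to $s$. Maps from a $2pn$-connective spectrum to $\Sigma^{2pn}H\pi_{2pn}A'$ form a discrete space. Hence, by naturality, the leading term of $\partial\phi_z$ factors as
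$$\mathcal M\to(\Sigma^{2pn}H\operatorname{Sym}^p\Lambda)^{tG}\to(\Sigma^{2pn}H\pi_{2pn}A')^{tG}.$$
The second map is $H\mathbb Z^{tG}$-linear. By Lemma 3, its source has homotopy $\mathbb F_p[b^{\pm1}]\operatorname{Nm}s$. This proves the last claim.

By our choice of $\eta$, the leading term of $\partial\mathcal Pz$ comes from the same source. It has odd degree, so it is zero. ∎

**Corollary 5.** *For $i\ge1$, the class $b^{p^{i-1}}$ lifts to $F^0R/F^{n_i}R$. Let $\theta_i\in\pi_{2p^{i-1}-1}F^{n_i}R$ be the boundary of a lift, and $h_i$ its leading term. Then*
$$\kappa_i=b^{(p-1)p^{i-1}}h_i$$
*lifts to $F^{n_i}R/F^{pn_i}R$. If the trace-zero element $s$ represents $h_i$ up to a unit of $\mathbb F_p[b^{\pm1}]$, the boundary of this lift has leading term $\alpha_i\bar\delta(s)$ with $\alpha_i\in\mathbb F_p$.*

*Proof.* All weights of $R$ are divisible by $p-1$. So $F^1=F^{n_1}$ and $F^{pn_i+1}=F^{n_{i+1}}$. Apply Lemma 4 inductively. ∎

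## 5. The coefficient ring

Let $I\subset\mathfrak m$ be the ideal of $E_*$ generated by the groups $R_{2n}$ with $q\nmid n$. For a homogeneous unit $v$, put $\epsilon(v)=gv/v-1$.

**Lemma 6.** *Let $v$ be a unit of weight prime to $p$.*

(a) *$\operatorname{Tr}t_j\in I^2$ for $j\le f$.*

(b) *The elements $g^at_j$ $(j<f)$ and $g^a\epsilon(v)$, for $0\le a\le p-2$, form a basis of $\mathfrak m/\mathfrak m^2$.*

(c) *The $g^at_j$ with $j<f$ generate $I$, and $\bar R_*:=(E_*/I)^\mu=(E_0/I)[t_f^{\pm1}]$.*

*Proof.* (a) Expand $g^px=x$. The coefficient of $x^{l+1}$ is $\operatorname{Tr}c_l$ plus products of at least two conjugates of earlier $c$'s. Those lie in $I$ when $l\le q$.

(b) Suppose the orbits of these elements do not span. Since $G$ is a $p$-group, there is then a $G$-stable homogeneous ideal $\mathfrak b\subsetneq\mathfrak m$ containing them and $\mathfrak m^2$, such that $G$ acts trivially on $\mathfrak m/\mathfrak b$. So $G$ acts trivially on $E_0/\mathfrak b$. It fixes $v$, whose weight is prime to $p$, so it acts trivially on $E_*/\mathfrak b$.

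Over $E_*/\mathfrak b$, the series $\gamma(x)=gx$ is thus an automorphism of the formal group law. By rigidity of endomorphisms, $1+\gamma+\dots+\gamma^{p-1}=0$. Hence $[p]$ is a multiple of $(\gamma-1)^{p-1}$.

The first nonzero term of the endomorphism $\gamma-1$ has $p$-power degree. That degree is at least $p^f$, since $t_1,\dots,t_{f-1}\in\mathfrak b$. So $[p](x)\equiv0$ modulo $x^{p^h}$. This forces $\mathfrak m\subset\mathfrak b$, a contradiction.

Each of the $f$ orbits has sum zero in $\mathfrak m/\mathfrak m^2$, by (a) and the identity $\operatorname{Nm}(1+\epsilon(v))=1$. Since $\dim\mathfrak m/\mathfrak m^2=f(p-1)$, we obtain a basis.

(c) Modulo the $g^at_j$ with $j<f$, the ring $E_0$ is topologically generated over $W$ by the $\mu$-invariant elements $g^a\epsilon(t_f)$. So $\mu$ acts trivially on this quotient in degree zero. Both claims follow. ∎

For a trace-zero element $s$, write $[s]$ for its class in $\hat H^{-1}$.

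**Lemma 7.** *Let $M_*=M_0[x_r^{\pm1}]$ be a graded $W$-algebra with $G$-action, with $M_0$ complete regular local with residue field $k$. Let $x_1,\dots,x_r$ be trace-zero elements of the same nonzero degree. Suppose the $g^ax_j/x_r$ $(j<r)$ and $g^a\epsilon(x_r)$, for $0\le a\le p-2$, form a regular system of parameters.*

*Then $M_*$ is a completion of $S=W\otimes\operatorname{Sym}(\bigoplus\Lambda x_j)[1/\operatorname{Nm}x_r]$, and*
$$\hat H^*(G;M_*)=k[[\operatorname{Nm}(x_j/x_r):j<r]][(\operatorname{Nm}x_r)^{\pm1},b^{\pm1}]\otimes\textstyle\bigwedge([x_1],\dots,[x_r]).$$

*Proof.* Let $\mathfrak n\subset S_0$ be the preimage of the maximal ideal. The completion of $S_0$ at $\mathfrak n$ is regular of dimension $r(p-1)$ and surjects onto $M_0$. So it equals $M_0$.

The module $\Lambda$ is a syzygy of the trivial module. So Lemma 3 gives the displayed formula for $S$, with polynomials in place of power series. Since $\mathfrak n$ is $G$-stable, completing $S$ is a flat base change over $S_0^G$. It therefore completes the Tate cohomology. ∎

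## 6. Proof of Theorem C

The main task is to compare $h_i$ with $t_i$.

By (T1) and (T2), $\theta_i$ is an equivariant map
$$\mathbf S_i=S^{2p^{i-1}-1+(n_i-p^{i-1})\lambda}\longrightarrow\tau_{\ge2n_i}R.$$
Its source has dimension $2n_i-1$, so it extends over $Z_i=\operatorname{cofib}(G_+\otimes\mathbf S_i\to\mathbf S_i)$. Nonequivariantly, $Z_i$ is a wedge of $p-1$ spheres with $\pi_{2n_i}Z_i\cong\Lambda$. Let $s_i\in R_{2n_i}$ be the image of the generator. It has trace zero, and $[s_i]=h_i$ up to a unit of $\mathbb F_p[b^{\pm1}]$.

Define $R$-modules with $G$-action by
$$C_j=\operatorname{cofib}(R\otimes Z_j\to R),\qquad K_j=(C_j^{\otimes_R(p-1)})_{h\Sigma_{p-1}},\qquad Q_i=K_1\otimes_R\dots\otimes_RK_{i-1}.$$

**Lemma 8.**

(a) *Nonequivariantly, $Q_i$ is the Koszul quotient of $R$ by the $g^as_j$, for $j<i$ and $0\le a\le p-2$.*

(b) *For $0\le r<p^{i-1}$, the class $b^r$ lifts to $(\tau_{\ge0}Q_i)^{tG}$.*

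(c) *The map $a^{p^i-p}:R\to S^{(p^i-p)\lambda}\otimes R$ factors $R$-linearly through the unit $R\to Q_i$.*

*Proof.* (a) Filter the map $\bigotimes_aR/g^as_j\to K_j$ by the number of odd cells. On both sides the associated graded is the exterior algebra on these $p-1$ cells.

(b) The class $b^{p^{j-1}}$ lifts to $\operatorname{cofib}(Z_j\to e)^{tG}$, because its boundary $\theta_j$ has been killed. Write $r$ in base $p$, and multiply at most $p-1$ such lifts for each $j<i$.

(c) The composite $Z_j\to e\to S^{n_j\lambda}\otimes e$ is a fixed-point class of the connective spectrum $DZ_j\otimes S^{n_j\lambda}\otimes e$. Its Tate image is the image of $\theta_j$ in $F^0R$, which is zero. By (T2) it is a transfer, so one more factor of $a$ kills it.

Thus $a^{p^j}$ extends over $C_j$. Now $K_j$ is a unital retract of $C_j^{\otimes(p-1)}$, and $(p-1)\sum_{j=1}^{i-1}p^j=p^i-p$. ∎

**Proposition 9.** *For $i<f$, the orbits of $s_i$ and $t_i$ span the same subspace of $\mathfrak m/\mathfrak m^2$. The element $s_f$ is a unit. For all $i\le f$, we have $\alpha_i\ne0$.*

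*Proof.* Use induction on $i$, and put $n=n_i$. If $i=f$, let $Q=Q_f$. If $i<f$, form the equivariant iterated cofibre
$$Q=Q_i/\big(N(t_i)^2,N(t_{i+1}),\dots,N(t_{f-1})\big).$$

*Step 1: the Tate cohomology of $Q$.* By Lemma 6 and induction,
$$(\operatorname{gr}_IE_*)^\mu=\bar R_*\otimes\operatorname{Sym}(\Lambda s_1\oplus\dots\oplus\Lambda s_{i-1}\oplus\Lambda t_i\oplus\dots\oplus\Lambda t_{f-1}).$$
The initial forms of the elements killed in $Q$ form a regular sequence. So $Q$ is even, and $\operatorname{gr}_IQ_*$ is the quotient by those initial forms. Apply Lemma 7 to $\bar R_*$, and use Lemma 3. This gives
$$\hat H^*(G;\operatorname{gr}_IQ_*)=k[b^{\pm1},\bar\delta(t_f)^{\pm1}]\otimes\textstyle\bigwedge([t_i],\dots,[t_f])\otimes k\{1,\bar\delta(t_i)\},$$
where the last factor is omitted if $i=f$.

The class $\bar\delta(t_f)$ has weight $pq$. For $i<f$, monomials in the other generators have weight at most $pn_i+\sum_jn_j<3q\le pq$. Also $n_{i+1}>pn_i$. Since the $I$-adic filtration is complete, $\hat H^*(G;Q_*)$ has exactly three nonzero rows in weights $0\le w\le pn$, for every $i\le f$. Each is free of rank one over $k[b^{\pm1}]$:

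| weight | generator | stems |
|---|---|---|
| $0$ | $1$ | even |
| $n$ | $[t_i]$ | odd |
| $pn$ | $\bar\delta(t_i)$ | even |

By Lemma 6, $Q_*$ has a quotient ring $\bar Q_*$ with trivial $G$-action. It is $k[t_f^{\pm1}][t_i]/(t_i^2)$ if $i<f$, and $k[t_f^{\pm1}]$ if $i=f$. The middle row injects into $\hat H^{\rm odd}(G;\bar Q_{2n})$.

Put $Q'=\tau_{[0,2pn]}Q$ and $\mathcal F^w=F^wQ'$.

*Step 2: $\pi_{\rm odd}\mathcal F^1\neq0$.* Suppose otherwise. For $1\le w\le n$, (T2) gives
$$\pi_{2w-1}Q'^{hG}=\pi_{2w-1}\mathcal F^w=\pi_{2w-1}\mathcal F^1=0.$$
So the unit of $Q'^{hG}$ extends over $\Sigma^{-2}\mathbb{CP}^{n+1}$. This produces a $G$-invariant class $x'=x+\sum_{w=1}^na_wx^{w+1}$ with $a_w\in Q_{2w}$. But $\bar Q_{2w}=0$ for $0<w<n$. So $gx'-x'$ reduces to $t_ix^{n+1}\neq0$, a contradiction.

*Step 3: $h_i$ is nonzero in the middle row.* Suppose it is zero. By Lemma 8(b) and the Leibniz rule, every $b^m$ then lifts to $\mathcal F^0$. Multiply these lifts by $\delta(t_i)$. Lemma 2 shows that $\pi_*\mathcal F^{pn}\to\pi_*\mathcal F^0$ is zero.

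So the differential from the middle row to the top row is surjective. In each stem it is a $k$-linear map of lines, so it is also injective. This contradicts Step 2.

*Step 4.* By Step 3, $s_i$ is nonzero in $\bar Q_*$. If $i=f$, it is therefore a unit. If $i<f$, its image in $\mathfrak m/\mathfrak m^2$ is $\mu$-invariant of weight $n_i$, so it lies in $k[G]t_i$. Being nonzero modulo $g-1$, it generates that module.

Finally, Lemma 2 shows that $\bar\delta(t_i)$, in stem $2n$, is hit from the middle row. In stem $2n+1$ that row is spanned by $\kappa_i$. Hence $\alpha_i\ne0$. ∎

*Proof of Theorem C.* Put $x_i=s_i/(\operatorname{Nm}u)^{p^{i-1}}$. By Lemma 6 and Proposition 9, Lemma 7 applies to $E_*$. It gives the stated $E_2$-page, with $y_j=\bar\delta(x_j/x_f)$ and $\Delta=\bar\delta(x_f^{-1})$. The class $\Delta$ has stem 2 and weight $p$.

Expanding in the regular parameters shows that $\mathcal A=\bar\delta(E_*)$. So $\mathcal A$ consists of permanent cycles. The $h_i$ are permanent cycles because they lift to $\theta_i$. Put $\delta_i=\alpha_i\bar\delta(s_i)$.

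Assume inductively that the page following the $(i-1)$st pair of differentials is
$$\mathcal A/(\delta_1,\dots,\delta_{i-1})[b^{\pm p^{i-1}}]\otimes\textstyle\bigwedge(h_i,\dots,h_f).\tag{2}$$
By Corollary 5, the next differential is $d_{2n_i+1}(b^{p^{i-1}})=h_i$. It replaces the generators $b^{\pm p^{i-1}},h_i$ by $b^{\pm p^i},\kappa_i$.

Since $(p-1)n_i<n_{i+1}$, the next one after that is $d_{2(p-1)n_i+1}(\kappa_i)=\delta_i$. The element $\delta_i$ is a nonzerodivisor, so we obtain (2) for $i+1$. After $i=f$ the page is zero. ∎

## 7. Proof of Theorem A

We construct an approximate Thom class and then show that its obstruction vanishes. Put
$$X_m=F(P^{mL},R),\qquad X'_m=F(P^{mV},R).$$
The inclusion $L\subset V$ gives a map $X'_m\to X_m$. On homotopy it is the inclusion $x^{pm}R_*[[x]]\subset x^mR_*[[x]]$. Taking the coefficient of $x^m$ defines an equivariant map
$$\ell:\ \mathcal C_m:=\tau_{\ge-2m}X_m\,/\,\tau_{\ge-2}X'_m\longrightarrow\Sigma^{-2m}HR_0.$$

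**Lemma 10.** *If $m$ is a power of $p$, there is a class $z_m\in\pi_0\mathcal C_m^{tG}$ such that $\ell(z_m)$ is a unit multiple of $b^m$.*

*Proof.* We first split the arrow $X'_m\to X_m$. Let $r>0$ be a primitive root modulo $p$. The $r$th power maps $L\lambda^j\to L\lambda^{jr}$ are equivariant along $(g,t)\mapsto(g,t^r)$. They induce a $G$-equivariant self-map $\psi$ of the arrow $P^{mL}\to P^{mV}$, acting on $H_{2j}$ by $r^j$.

The telescopes of $\prod_{j\neq i}(\psi-r^j)$, for $0\le i,j\le p-2$, split this arrow after $p$-completion. Thus $X'_m\to X_m$ splits equivariantly according to weight modulo $p-1$. Call the summand of weights congruent to $-1$ the *main summand*. Projection onto it does not change $\ell$.

For $m=1$, the cofibre $X_1/X'_1$ is the reduced $R$-cochain spectrum of $P_1$, whose underlying space is $\mathbb{CP}^{p-1}$. Restriction to $\mathbb P(1\oplus\lambda)=S^\lambda$ identifies its main summand with $S^{-\lambda}\otimes R$. Let $z_1$ correspond to $1\in\pi_0F^0R=\pi_0F^{-1}(S^{-\lambda}\otimes R)$.

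For the inductive step, multiplication gives a power structure from
$$(\tau_{\ge-2}X'_m\to\tau_{\ge-2m}X_m)\quad\text{to}\quad(\tau_{\ge-2p}X'_{pm}\to\tau_{\ge-2pm}X_{pm}).$$
Here $U(p)$ acts through $mL\otimes\mathbb C^p\subset mV\otimes\mathbb C^p$. The power structure is compatible with $\ell$, since the relevant mapping spaces into Eilenberg–Mac Lane spectra are discrete. So $\ell(\mathcal Pz_m)=\ell(z_m)^p$.

By Lemma 4(b), we may replace $\tau_{\ge-2p}X'_{pm}$ by $\tau_{>-2p}X'_{pm}$. On the main summand this equals $\tau_{\ge-2}X'_{pm}$. Projecting to that summand gives $z_{pm}$. ∎

For an even $E$-module $M$ with $G$-action, put $A_m(M)=F(P/P_m,M)$.

**Lemma 11.** *The map $\pi_{-1}F^{-1}A_m(E)\to\pi_{-1}F^{-p^f}A_m(E)$ is zero.*

*Proof.* Let $Q=E\otimes_RQ_f$, so that $Q_*=E_*/I$.

*Step 1: a gap for $Q$.* By Lemma 7, $\hat H^*(G;Q_*)=k[\Delta^{\pm1},b^{\pm1}]\otimes\bigwedge(h_f)$. By Theorem C and Lemma 8(b), the only differentials leaving even stems are
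$$d_{2q+1}(\Delta^jb^r)=\lfloor r/p^{f-1}\rfloor\,\Delta^jb^{r-p^{f-1}}h_f.$$
The spectral sequence is zero from a finite page on. Hence $\pi_{-1}F^wQ$ is detected by the targets in weight at least $w$ of differentials whose sources have weight below $w$.

The classes in stem zero are $\Delta^{-r}b^r$, of weight $-pr$. So the condition is $-pr<w\le q-pr$.

* For $0\le w\le p-2$, it forces $0\le r<p^{f-1}$, and these classes are cycles. So $\pi_{-1}F^wQ=0$.
* For $w=-1$, only $r=p^{f-1}$ contributes. So $\pi_{-1}F^{-1}Q$ is detected by $k\cdot\Delta^{-p^{f-1}}h_f$.

Let $\mathcal N$ be the kernel of $\pi_{-1}F^{-1}E\to\pi_{-1}F^{-p^f}E$. Since $\theta_f$ dies in $F^0$, this kernel contains $\delta(v)\theta_f$ for every $v\in E_{-2p^{f-1}}$. Hence $\mathcal N$ surjects onto $\pi_{-1}F^{-1}Q$.

*Step 2: cells.* The quotient $P_{j+1}/P_j$ has cells $S^{j\rho+i\lambda}$ for $0\le i\le p-1$. By $\rho$-periodicity and (T1), the $i$th cell contributes $\pi_{-1}F^{i-1}Q$ to $\pi_{-1}F^{-1}$. By Step 1, only the bottom cell contributes.

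The normed Thom class $Y_j$ gives a map $E\simeq S^{-j\rho}\otimes E\to A_j(E)$ which splits restriction to that cell. So every class in $\pi_{-1}F^{-1}A_j(Q)$ is the sum of a class from $Y_j\mathcal N$ and a class from $A_{j+1}(Q)$.

*Step 3: summation.* For $M=E$ or $Q$, we have $\lim_jF^wA_j(M)=0$. Indeed $\pi_*A_j(M)=x^{pj}M_*[[x]]$, and the Tate construction commutes with limits of uniformly bounded below towers.

So, given classes $\nu_j\in\pi_*F^wA_j(M)$ for $j\ge m$, there is a unique sequence $\sigma_j$ with $\sigma_j-\sigma_{j+1}=\nu_j$. Define $\sum\nu_j=\sigma_m$. This sum is natural in $w$ and $M$.

Now let $\theta\in\pi_{-1}F^{-1}A_m(E)$. Iterating Step 2 gives $\nu_j\in Y_j\mathcal N$ such that $\theta-\sum\nu_j$ maps to zero in $F^{-1}A_m(Q)$. By Lemma 8(c) and (T1), this difference dies in weight $-1-(p^f-p)$, hence in weight $-p^f$. Each $\nu_j$ also dies in weight $-p^f$, and so does their sum. ∎

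*Proof of Theorem A.* Put $n=p^f$, and replace $R$ by $E$ in $X_n$ and $X'_n$. By Lemma 11, the boundary of $z_n$ dies in $F^{-n}X'_n$. So the image of $z_n$ in $F^{-n}X_n/F^{-n}X'_n$ lifts to $\pi_0F^{-n}X_n$, with the same value of $\ell$.

By (T1) and (T2), this lift comes from a $G\times\mathbb T$-equivariant map
$$U:S^{nL}\to S^{n\lambda}\otimes E.$$
Its underlying class in $E_0$ is a unit modulo traces. Traces lie in $\mathfrak m$, so it is a unit.

Divide $U$ by its restriction to $G$. The result is an equivariant map $S^{nL}\to\Sigma^{2n}E$, that is, a map $(\mathbb{CP}^\infty)^{nL}\to\Sigma^{2n}EO$. It restricts to 1 on the bottom cell. Hence $\Theta$ divides $p^f$.

Suppose $p^{f-1}L$ were $EO$-orientable. Pull its Thom class back along $\lambda:BG\to\mathbb{CP}^\infty$. This gives an equivariant map $S^{p^{f-1}\lambda}\to\Sigma^{2p^{f-1}}E$ with underlying class 1. Then $b^{p^{f-1}}$ is a permanent cycle. But $h_f$ is nonzero on the page (2) with $i=f$, so this contradicts Theorem C. ∎

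## 8. Proof of Theorem B

**The group $G$.** The units $N(u)$ and $U|_G$ have degrees $\rho$ and $p^f(2-\lambda)$. Since
$$2p^{f+1}=p^f\rho+(p-1)p^f(2-\lambda),$$
the spectrum $EO$ is $2p^{f+1}$-periodic.

Conversely, a unit in $\pi_{2m}EO$ gives an invertible permanent cycle of weight $m$ and stem $2m$. On each page (2), it equals a unit of $\mathcal A$ times $b^j$, plus terms containing at least two $h$'s. Comparing degrees gives $j=(p-1)m/p$. If $j$ had $p$-adic valuation $i-1<f$, this class would support a nonzero $d_{2p^i-1}$. So $p^{f+1}\mid m$.

**A vanishing line.** The boundary of the lift of $\kappa_f$ lies in $F^{pq}E$, has invertible leading term, and dies in $F^qE$. By completeness, every structure map $F^{w+(p-1)q}E\to F^wE$ is null. By (T1) and (T2), $a^{(p-1)q}$ is a transfer. Hence $a^{(p-1)q+1}=0$.

Let $H\supset G$ be a cyclic subgroup of $\operatorname{Aut}(\Gamma)$ of order $p^n$. As in [DLS], apply the norm from $G$ to $H$. It shows that the Euler class of a free $H$-representation of complex dimension
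$$c=p^{n-1}\big((p-1)q+1\big)<(p-1)p^{f+n-1}$$
vanishes in $E$. Facts (T1) and (T2) apply equally to $H$ and its free representations. So for every even $E$-module $M$ with $H$-action,
$$\pi_{-1}(\tau_{\ge2w}M)^{hH}\to\pi_{-1}(\tau_{\ge2}M)^{hH}\quad\text{is zero when }w>c.\tag{3}$$

**Cyclic $p$-groups.** We follow the induction of [D+]. Let $n\ge2$, let $H'\subset H$ have index $p$, and let $\lambda'$ be a faithful character of $\bar H=H/H'$. Put $m=p^{f+n-1}$. We first produce an $H$-equivariant unit of degree $m(2-\lambda')$.

Let $R'=E^{h\mu_{p-1}}$. Consider the filtered $\mathbb E_\infty$-ring with $\bar H$-action
$$\mathcal R^w=\tau_{\ge0}\big((\tau_{\ge2w}R')^{hH'}\big).$$
The quotient $\mathcal R^0/\mathcal R^1$ is discrete, and $\mathcal R^1=\mathcal R^{p-1}$. So the class $b$ for $\bar H$ is defined in $(\mathcal R^0/\mathcal R^{p-1})^{t\bar H}$.

By Lemma 1, the Burnside ring elements $N_G^H(p)$ and $N_G^H([G])$ agree in $\pi_0R'^{hH}$. As $H$-sets they have $p$ fixed points and no fixed points, respectively. All other orbits are induced from $H'$. Hence $p=0$ in $\pi_0(\mathcal R^0)^{t\bar H}$.

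Lemma 4(a), applied repeatedly, now lifts $b^m$ to $(\mathcal R^0/\mathcal R^w)^{t\bar H}$ for $w=(p-1)m$. Put $M=S^{m(\lambda'-2)}\otimes E$. By (T2), we get a class in $\pi_0(\tau_{[0,2w)}M)^{hH}$ whose underlying class is a unit. Since $w>c$, statement (3) shows that this unit lifts to $\pi_0M^{hH}$.

By induction, there is an $H'$-equivariant unit of degree $2m$. Its norm has degree $m(2+(p-1)\lambda')$. Multiplying by the $(p-1)$st power of the unit just constructed gives a unit of degree $2pm=2p^{f+n}$.

**General $\Pi$.** Its Sylow $p$-subgroup $H$ is cyclic and normal [He]. Multiply together the $[\Pi:H]$ conjugates of a unit in $\pi_{2|H|p^f}E^{hH}$. The product is a unit of degree $2|\Pi|p^f$ in $(\pi_*E^{hH})^{\Pi/H}=\pi_*E^{h\Pi}$. ∎
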